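# Jean Taylor's theorem in every codimension, with the optimal gauge condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E\subset\mathbb R^n$ be a two-dimensional Almgren almost-minimal set with gauge $h$. If $\int_0\sqrt{h(r)}\,dr/r<\infty$, we prove that $E$ has a unique tangent cone at every point and is locally $C^1$-diffeomorphic to it. No full-length or integrability hypothesis is needed, and the condition on $h$ is sharp. We also show that David's bi-Hölder theorem holds for every gauge.

## 1. Results

Let $n\ge3$. A *gauge* is a nondecreasing function $h:(0,\infty)\to[0,\infty]$ with $h(0+)=0$. Let $E$ be relatively closed in an open set $U\subset\mathbb R^n$, with locally finite $\mathcal H^2$-measure. As in [D1, Definition 4.8], $E$ is *almost minimal with gauge $h$* if
$$\mathcal H^2(E\setminus\varphi_1(E))\le \mathcal H^2(\varphi_1(E)\setminus E)+h(\delta)\delta^2$$
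for every homotopy $\varphi_t:U\to U$ with $\varphi_0=\mathrm{id}$ and $\varphi_1$ Lipschitz, whose moved points and their images lie in a compact subset of $U$ of diameter $<\delta$. It is *minimal* if $h=0$. All such sets are assumed *reduced*, that is, equal to the support in $U$ of $\mathcal H^2|_E$. Minimal cones are nonempty and centered at $0$.

Write $B_r=B(0,r)$, $S=\partial B_1$, $E_{x,r}=(E-x)/r$, $\theta_E(x,r)=r^{-2}\mathcal H^2(E\cap B(x,r))$, and
$$d_{x,r}(E,F)=r^{-1}\sup_{E\cap B(x,r)}\operatorname{dist}(\cdot,F)+r^{-1}\sup_{F\cap B(x,r)}\operatorname{dist}(\cdot,E).$$
The density of a cone $X$ is $\theta(X)=\mathcal H^2(X\cap B_1)$.

### Previous results

* Taylor [T] proved that for $n=3$ and $h(r)\le Cr^\alpha$, the set $E$ is locally $C^{1,\beta}$-equivalent to a minimal cone.
* David [D1, Theorem 16.1] proved bi-Hölder equivalence for all $n$, assuming $\int_0h(r)\,dr/r<\infty$. He left open whether this condition is sharp, and whether $E$ can have different tangent cones at one point.
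* David [D2, Theorem 1.15] proved uniqueness and $C^{1,\beta}$-equivalence for power gauges, provided some tangent cone has the *full-length property*. Under that proviso he also obtained $C^1$-equivalence when $h$ is a sufficiently large negative power of $\log(1/r)$. Minimal cones are not classified for $n\ge4$, and it is not known whether they all have full length.
* Colombo, Edelen and Spolaor [CES] proved a related result for stationary varifolds near *integrable* polyhedral cones.

To my knowledge these are the best results in higher codimension; see the recent account in [HLZ]. The classification of entire minimal sets by Caselli and Lihn [CL] concerns $\mathbb R^3$.

### New results

**Theorem A.** *The set $\Theta$ of densities of two-dimensional minimal cones in $\mathbb R^n$ is finite. Let $E$ be almost minimal with an arbitrary gauge, and let $x\in E$. Then $\theta_E(x)=\lim_{r\to0}\theta_E(x,r)$ exists, and every blow-up limit at $x$ is a minimal cone. For every $\tau\in(0,1)$ and all small $r$, there are a minimal cone $Z$ and an embedding $f:B_2\to\mathbb R^n$ such that*
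$$\begin{gathered}|f(y)-y|\le\tau,\qquad B_{2-\tau}\subset f(B_2),\qquad E_{x,r}\cap B_{2-\tau}\subset f(Z\cap B_2)\subset E_{x,r},\\ (1-\tau)|y-z|^{1+\tau}\le|f(y)-f(z)|\le(1+\tau)|y-z|^{1-\tau}\quad\text{for }|y-z|\le1.\end{gathered}\tag{1.1}$$

**Theorem B.** *Suppose in addition that*
$$\int_0\sqrt{h(r)}\,\frac{dr}r<\infty.\tag{1.2}$$

1. *$E$ has a unique blow-up limit $X=T_xE$ at $x$.*
2. *There is a $C^1$ diffeomorphism $\Psi$ from a neighborhood $V$ of $x$ onto a ball $B_\rho$, with $\Psi(x)=0$, $D\Psi(x)=I$ and $\Psi(E\cap V)=X\cap B_\rho$.*
3. *If $h(r)\le Cr^\alpha$ for small $r$, with $\alpha>0$, then $d_{x,r}(E,x+X)=O(|\log r|^{-\beta})$, where $\beta=\beta(n)>0$.*
4. *If $E$ is minimal in all of $\mathbb R^n$, it has a unique tangent cone at infinity.*

**Theorem C.** *Let $h$ be a gauge such that $h(r)/r^2$ is nonincreasing and (1.2) fails. Then some almost-minimal set in $\mathbb R^n$ with gauge $h$ has a continuum of blow-up limits at $0$. In particular, it is not $C^1$-equivalent to a cone there.*

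For example, with $h(r)=(\log(e+1/r))^{-b}$, bi-Hölder regularity holds for all $b>0$, and $C^1$ regularity holds exactly for $b>2$. We do not claim $C^{1,\beta}$ regularity without full length.

The main step is an epiperimetric inequality valid at every minimal cone (Proposition 6). The idea of finding a net of curves in a spherical slice and comparing it with a geodesic net is David's [D2]. We subdivide the net very finely. This lets us collapse the slice onto the geodesic net at small cost, and reduces the problem to a finite-dimensional analytic function.

The use of Łojasiewicz's inequality for tangent cones is due to Simon [Si]. Its epiperimetric and two-sided forms, for cones with smooth link, are in [EnSV] and [EdSV]. At flat points, condition (1.2) is classical for almost-minimizing currents [DS], and regularity without a Dini condition is known for almost minimizers of perimeter [AP].

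## 2. Preliminaries

Constants $C,c$ depend only on $n$ unless indicated otherwise. Sets converge in the local Hausdorff sense. Put $\omega(r)=9h(3r)$. If $\overline B_r\subset U$, and $f$ is Lipschitz, maps $\overline B_r$ into itself and is the identity outside it, then
$$\mathcal H^2(E\cap \overline B_r)\le\mathcal H^2(f(E\cap\overline B_r))+\omega(r)r^2.\tag{2.1}$$

A sequence $(E_k)$ is *admissible* if $0\in E_k$ and $E_k$ is almost minimal in $B_{R_k}$ with gauge $h_k$, where $R_k\to\infty$ and $h_k(R_k)\to0$. It is *Dini admissible* if moreover $\int_0^1\sqrt{\omega_k}\,dr/r\to0$. Both properties pass to $(E_k)_{y_k,s_k}$ when $y_k\in E_k$ and $s_k>0$ are bounded. Blow-up sequences of a fixed set are admissible, and are Dini admissible under (1.2).

We use the following published facts.

**(F1)** Almost-minimal sets are rectifiable. Moreover $C^{-1}\le\theta_E(x,r)\le C$ if $x\in E$, $B(x,2r)\subset U$ and $h(2r)\le C^{-1}$ [D1, §2].

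**(F2)** An admissible sequence has a convergent subsequence. If $E_k\to F$, then $F$ is minimal in $\mathbb R^n$ and $\mathcal H^2|_{E_k}\rightharpoonup\mathcal H^2|_F$ [D1, Lemmas 3.3, 3.12, 4.7].

**(F3)** Let $F\ni0$ be minimal in $\mathbb R^n$. Then $\theta_F(0,\cdot)$ is nondecreasing. If it is constant on $(a,b)$, then $F$ agrees in $\{a<|y|<b\}$ with a minimal cone of that density [D1, Proposition 5.16, Theorem 6.2].

**(F4)** The link $X\cap S$ of a minimal cone is a finite union of great circles and great-circle arcs of length at least $l_0(n)>0$. They meet only at endpoints, and at each endpoint exactly three arcs meet at $120^\circ$. Planes have density $\pi$. A *$Y$-cone*, formed by three half-planes meeting at $120^\circ$ along a line called the spine, has density $3\pi/2$. All other minimal cones have larger density [D1, Proposition 14.1, Lemma 14.12].

**(F5)** For each $\tau$ there is $\varepsilon>0$ with the following property. Let $x\in E$. Suppose that for all $y\in E\cap B(x,3r)$ and $t\le3r$, some translate $Z(y,t)$ of a minimal cone satisfies $d_{y,t}(E,Z(y,t))\le\varepsilon$, and that $Z(x,3r)$ is centered at $x$. Then (1.1) holds with $Z$ isometric to $Z(x,3r)$. This is the theorem of [DDT], in the form of [D1, Corollary 15.11].

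**(F6)** If $L$ is real analytic near a critical point $p_0$, there is $q\in(1,2)$ such that $|L(p)-L(p_0)|^q\le C_L|\nabla L(p)|^2$ near $p_0$ [Ł].

### Competitors built from one slice

Put $\theta(r)=\theta_E(0,r)$, $K_r=S\cap r^{-1}E$ and $\ell(r)=\mathcal H^1(K_r)$. For almost every $y\in E$, let $y^\perp$ be the component of $y$ normal to $E$, and define $\vartheta\in[0,\pi/2]$ by $\sin\vartheta=|y^\perp|/|y|$. The coarea formula reads
$$\int_E g\cos\vartheta\,d\mathcal H^2=\int\rho\int_{K_\rho}g(\rho z)\,d\mathcal H^1(z)\,d\rho .$$
Call $r$ *good* if $\ell(r)<\infty$ and $r$ is a Lebesgue point of $\rho\mapsto\int_{K_\rho}\phi\,d\mathcal H^1$ for every $\phi\in C(S)$. Since $C(S)$ is separable, almost every $r$ is good. We write $\operatorname{lip}$ for the pointwise upper Lipschitz constant.

**Lemma 1.** *Suppose that $\overline B_1\subset U$ and $1$ is good. Let $W$ be an open neighborhood of $K_1$ in $S$. Let $\Xi:[0,1]\times W\to\overline B_1$ be locally Lipschitz, with $\Xi(0,z)=0$ and $\Xi(1,z)=z$. Suppose that $\operatorname{lip}_s\Xi\cdot\operatorname{lip}_z\Xi\le s\,\Phi(z)$ on $(a,1)\times W$, where $0\le a<1$ and $\Phi$ is bounded and upper semicontinuous. Then*
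$$\theta(1)\le\mathcal H^2\big(\Xi([0,a]\times W)\big)+\frac{1-a^2}2\int_{K_1}\Phi\,d\mathcal H^1+\omega(1).$$

*Proof.* Replace $\Xi$ by $\chi\Xi+(1-\chi)sz$, where $\chi(z)$ is a cutoff supported in $W$ and equal to $1$ near $K_1$. The new map is Lipschitz on $[0,1]\times S$. For small $\eta$ put $\rho(s)=1-\eta(1-s)$, and define
$$f(\rho(s)z)=\Xi(s,z)\quad(0\le s\le1),\qquad f=0\text{ on }B_{1-\eta},\qquad f=\mathrm{id}\text{ off }B_1 .$$
Since $E$ is closed, $\chi=1$ near all the slices $K_{\rho(s)}$. The part of $E$ in $\overline B_{\rho(a)}$ is mapped into the original set $\Xi([0,a]\times W)$.

At almost every $y=\rho(s)z\in E$ with $s>a$, the tangent plane has an orthonormal basis $v,\ \cos\vartheta\,z+\sin\vartheta\,w$ with $v,w\perp z$. The derivatives of $f$ along these vectors are bounded by $\rho^{-1}\operatorname{lip}_z\Xi$ and $\eta^{-1}\cos\vartheta\operatorname{lip}_s\Xi+C_\Xi$. By the area and coarea formulas, the image of this part has area at most
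$$\int_a^1s\int_{K_{\rho(s)}}\Phi\,d\mathcal H^1\,ds+C_\Xi\,\mathcal H^2(E\cap B_1\setminus B_{1-\eta}).$$
Apply (2.1), replace $\Phi$ by a continuous majorant, and let $\eta\to0$, using that $1$ is good. Then take the infimum over majorants. ∎

With $\Xi(s,z)=sz$ and $a=0$, Lemma 1 shows that the *defect*
$$\mathcal D(r)=\tfrac12\ell(r)-\theta(r)+\omega(r)$$
is nonnegative at good radii. Integration by parts and the coarea formula give
$$\theta(r)-\theta(s)=\int_s^r(\ell-2\theta)\frac{d\rho}\rho+\int_{E\cap B_r\setminus B_s}\frac{1-\cos\vartheta}{|y|^2}.$$
Consequently
$$\theta(r)-\theta(s)+2\int_s^r\omega\,\frac{d\rho}\rho\ \ge\ 2\int_s^r\mathcal D\,\frac{d\rho}\rho+\frac12\int_{E\cap B_r\setminus B_s}\frac{|y^\perp|^2}{|y|^4}.\tag{2.2}$$

## 3. Densities for an arbitrary gauge

**Lemma 2.** *$\Theta$ is finite.*

*Proof.* Suppose that minimal cones $X_k$ have distinct densities. Cut their links into arcs with lengths in $[\min(l_0,\frac12),1]$. By (F1) the number of arcs is bounded. After extraction, the resulting graphs are all isomorphic, and their tuples of vertices $p_k$ converge to some $p_0$.

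Let $d$ be the spherical distance. The function $L(p)=\sum_{\text{edges }ab}d(p_a,p_b)$ is analytic near $p_0$. The unit tangents at each vertex sum to zero, so $\nabla L(p_k)=0$. By (F6), $2\theta(X_k)=L(p_k)=L(p_0)$ for large $k$, a contradiction. ∎

The gaps in $\Theta$ prevent the errors in (2.2) from accumulating.

**Lemma 3.** *For each $\varepsilon>0$ there is $\delta>0$ such that, if $x\in E$, $B(x,r/\delta)\subset U$ and $h(r/\delta)\le\delta$, then $\theta_E(x,s)\le\theta_E(x,r)+\varepsilon$ for all $s\le r$.*

*Proof.* Choose $\eta\in(0,\varepsilon/2)$ so that every closed interval of length $\varepsilon/2$ contains a closed interval of length $\eta$ at distance at least $\eta$ from $\Theta$. For small $\delta$ we have:

(i) $\theta_E(x,s)\le\theta_E(x,r)+\eta$ for $r/2\le s\le r$;

(ii) if $\operatorname{dist}(\theta_E(x,r),\Theta)\ge\eta$, then $\theta_E(x,r/2)\le\theta_E(x,r)$.

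Statement (i) follows from (2.2). If (ii) failed for arbitrarily small $\delta$, we would obtain an admissible sequence $E_k\to F$ with $\theta_{E_k}(0,\frac12)>\theta_{E_k}(0,1)\to\theta_*\notin\Theta$. By (F2),
$$\theta_F(0,1)\le\theta_*\le\lim_{s\downarrow1/2}\theta_F(0,s).$$
Then (F3) gives $\theta_*\in\Theta$, a contradiction.

Both statements remain valid at all smaller radii. Choose $[a-\eta,a]\subset[\theta_E(x,r),\theta_E(x,r)+\varepsilon/2]$ at distance at least $\eta$ from $\Theta$. By induction, $\theta_E(x,2^{-j}r)\le a$ for all $j$: use (i) when the current value is below $a-\eta$, and (ii) otherwise. Then (i) handles the intermediate radii. ∎

Lemma 3 shows that $\theta_E(x)$ exists. By (F2) and (F3), every blow-up limit at $x$ is a minimal cone of this density, so $\theta_E(x)\in\Theta$. Call $x$ a *$P$-point* if its density is $\pi$, and a *$Y$-point* if it is $3\pi/2$.

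**Lemma 4.** *Let $E_k\to F$ be admissible, and let $y_k\in E_k$ converge to $y$.*

*(a) $\theta_{E_k}(y_k)\le\theta_F(y)$ for large $k$.*

*(b) If equality holds for all large $k$ and $s_k\to0$, then every subsequential limit of $(E_k)_{y_k,s_k}$ is a minimal cone of density $\theta_F(y)$.*

*Proof.* For $t_k\to0$ and fixed $\rho>0$, Lemma 3 and (F2) give
$$\theta_{E_k}(y_k)-o(1)\le\theta_{E_k}(y_k,t_k)\le\rho^{-2}\mathcal H^2(F\cap\overline B(y,\rho))+o(1).$$
Let $\rho\to0$. Since $\Theta$ is finite, (a) follows. In case (b), we get $\theta_{E_k}(y_k,Rs_k)\to\theta_F(y)$ for every $R>0$, and (F2), (F3) apply. ∎

Applied to blow-ups, (a) shows that the $P$-points form a relatively open subset of $E$.

## 4. Proof of Theorem A

Call $z\in F$ *tame, with model $Z$*, if $F$ agrees near $z$ with $z+Z$, where $Z$ is a plane or a $Y$-cone. Tame points form an open subset of $F$. By (F4), every nonzero point of a minimal cone is tame.

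**Lemma 5.** *Let $E_k\to F$ be admissible, and let $z\in F$ be tame with model $Z$.*

*(a) If $y_k\in E_k$, $y_k\to z$ and $s_k\to0$, then every subsequential limit of $(E_k)_{y_k,s_k}$ is a translate of a plane or a $Y$-cone.*

*(b) For each small $r>0$ there are, for large $k$, embeddings $f_k:F\cap\overline B(z,r)\to E_k$ that converge uniformly to the inclusion and whose images contain $E_k\cap B(z,r/2)$.*

*(c) If $Z$ is a $Y$-cone, there are $Y$-points $w_k\in E_k$ with $w_k\to z$.*

*Proof.* First note that (a), at all points of $F$ near $z$, implies (b). Indeed, by compactness the hypothesis of (F5) then holds in $B(z_k,3r)$ with $\varepsilon_k\to0$, where $z_k\in E_k$ tends to $z$. At scales tending to $0$ we use (a), and at other scales we use $E_k\to F$. So (1.1) holds with $\tau_k\to0$ and cones $Z_k$ isometric to $Z$. These converge to $Z$. Composing with isometries that tend to the identity gives $f_k$.

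If $Z$ is a plane, (a) follows from Lemma 4, since $\pi=\min\Theta$. This also proves (b) for planes.

We prove (c) by a parity argument, following the idea of [D1, §17]. Take $z=0$. If (c) fails, then for some small $r$ and infinitely many $k$, the set $E_k\cap B_r$ consists of $P$-points, by Lemma 4(a). The planar case of (b), applied to blow-ups at these points, shows that it is a topological surface without boundary.

Let $P$ be the orthogonal projection onto the plane of one face of $Z$, and let $O$ be the open disk of radius $r/4$ about $0$ in that plane. Since $|Py|\ge|y|/2$ on $Z$, the map
$$P:E_k\cap B_r\cap P^{-1}(O)\to O$$
is proper for large $k$. Its degree modulo $2$ is therefore constant on $O$.

Fix one point of $O$ on each side of the spine. They have respectively one and two preimages in $Z$. Near each preimage, $E_k$ is parametrized by the planar case of (b), and $P\circ f_k$ converges uniformly to an affine isomorphism. So each preimage contributes $1$ to the degree. This gives $1\equiv2\pmod 2$, a contradiction.

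It remains to prove (a) for a $Y$-cone. Let $\Sigma_k$ be the set of $Y$-points of $E_k$. Choose $w_k\in\Sigma_k$ with $d_k=|y_k-w_k|\le\operatorname{dist}(y_k,\Sigma_k)+s_k$. By (c), $d_k\to0$. If $d_k/s_k$ is bounded along a subsequence, apply Lemma 4(b) at $w_k$.

If $d_k/s_k\to\infty$, then after extraction $(E_k)_{w_k,d_k}$ converges to a $Y$-cone $Z'$, and $(y_k-w_k)/d_k\to y'\in Z'$. The rescaled sets have no $Y$-point in $B(y',1/2)$ for large $k$. By (c), $y'$ is off the spine of $Z'$. Now apply the planar case of (a), with scales $s_k/d_k$. ∎

*Proof of Theorem A.* Only (1.1) remains. Let $y_k\in E$ tend to $x$, let $t_k\to0$, and put $d_k=|y_k-x|$. We pass to subsequences freely.

If $d_k/t_k$ is bounded, every limit of $E_{y_k,t_k}$ is a translate of a blow-up limit at $x$. If $d_k/t_k\to\infty$, then $E_{x,d_k}$ converges to a minimal cone, and $(y_k-x)/d_k$ converges to a tame point of it, so Lemma 5(a) applies. In both cases the limit of $E_{y_k,t_k}$ is a translate of a minimal cone. It is centered at $0$ when $y_k=x$.

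By compactness, the hypothesis of (F5) holds for all small $r$. ∎

## 5. An epiperimetric inequality at every minimal cone

**Proposition 6.** *There are $q\in(1,2)$ and $C$, depending only on $n$, with the following property. Let $E_k\to X$ be admissible, where $X$ is a minimal cone, and suppose that $1$ is a good radius for each $E_k$. Then, for large $k$,*
$$|\theta_k(1)-\theta(X)|^q\le C\big(\mathcal D_k(1)+\omega_k(1)\big).\tag{5.1}$$

*Proof.* It suffices to find $q$ and $C$ depending on $X$. Indeed, (5.1) then holds for all sets in some neighborhood of $X$ that are almost minimal in a large enough ball with small enough gauge. By Lemma 2 and (F2), we can shrink this neighborhood so that all minimal cones in it have the same density. The space of minimal cones is compact, so finitely many such neighborhoods cover it. Take the largest $q$ and $C$.

The left side of (5.1) tends to $0$. Along any subsequence violating (5.1), we therefore have $\mathcal D_k(1)\to0$, and we may assume this from now on. Writing $K^k=E_k\cap S$ and $K^0=X\cap S$, we get
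$$\mathcal H^1(K^k)\to\mathcal H^1(K^0)=2\theta(X).\tag{5.2}$$

**Step 1: continua in the slice.** Let $T\subset K^0$ be a closed subtree of sufficiently small diameter, depending on $X$. We claim that there are continua $C_k(T)\subset K^k$ converging to $T$.

For small $\sigma$, the set $Q=\{\rho z:z\in T,\ |\rho-1|\le\sigma\}$ lies in the domain of maps $f_k$ from Lemma 5(b). For large $k$, the closed set $\{y\in Q:|f_k(y)|=1\}$ separates $(1-\sigma)T$ from $(1+\sigma)T$ in $Q$. The space $Q$ is a contractible, locally connected continuum. By the Phragmén–Brouwer property [W, II.4], this closed set contains a continuum that also separates the two sides.

That continuum meets every radial segment of $Q$, and $|y|\to1$ uniformly on it. Its image under $f_k$ is the required $C_k(T)$.

We recall that continua of finite length are arcwise connected, and that length is lower semicontinuous along continua (Gołąb's theorem) [F, Chapter 3]. If compact sets $A_k\subset K^k$ converge to a finite union $A$ of closed arcs, then
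$$\limsup\mathcal H^1(A_k)\le\mathcal H^1(A).\tag{5.3}$$
To see this, fill all but an arbitrarily small length of $K^0\setminus A$ by finitely many disjoint short closed arcs. Their continua are eventually disjoint from each other and from $A_k$. Now use Gołąb's theorem and (5.2).

In particular, if $\mathcal H^1(T\cap T')>0$, then $C_k(T)$ meets $C_k(T')$ for large $k$. Otherwise Gołąb's theorem and (5.3) would give $\mathcal H^1(T)+\mathcal H^1(T')\le\mathcal H^1(T\cup T')$.

**Step 2: a fine net in the slice.** Fix a small $\lambda>0$, depending only on $X$; its final restriction appears in Step 4. Cut $K^0$ into arcs with lengths in $[3\lambda,6\lambda]$, with all triple points among the cut points. For each cut point $v$, let $T_v$ be the star formed by the two or three arms of length $\lambda$ issuing from $v$. Call the closures of the remaining pieces *middle arcs*. The arms and middle arcs are the edges of a graph $\Gamma$ with underlying set $K^0$. Let $p_0$ be its tuple of vertices.

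Apply Step 1 to slight enlargements of the stars and middle arcs, and let the enlargement tend to $0$ slowly with $k$. We obtain continua in $K^k$ converging to the stars and middle arcs. For large $k$, two of them meet exactly when their limits meet.

In the continuum of each middle arc, choose a simple arc that joins the two neighboring star continua and meets them only at its endpoints. These endpoints converge to the ends of the middle arc.

In the continuum of $T_v$, join the two or three endpoints so obtained by a simple arc or tripod. In the first case, mark a point of the arc converging to $v$. In the second, any limit $b$ of the branch points satisfies $\sum_i d(b,a_i)\le3\lambda$ by (5.3), where the $a_i$ are the ends of $T_v$. The function $\sum_id(\cdot,a_i)$ is strictly convex near $T_v$, has a critical point at $v$, and equals $3\lambda$ there. Hence $b=v$.

We have found vertex tuples $p_k\to p_0$ and, for each edge of $\Gamma$, a simple arc in $K^k$ joining the corresponding vertices of $p_k$. These arcs have disjoint interiors.

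Drop the index $k$, and write $K=K^k$ and $p=p_k$. Let $N$ be the geodesic net with graph $\Gamma$ and vertices $p$, and let $L(p)$ be its length. As in Lemma 2, $L$ is analytic near its critical point $p_0$. For an edge $e$ of $N$, let $g_e\subset K$ be the corresponding arc. Put
$$\Delta_e=\mathcal H^1(g_e)-|e|\ge0,\qquad\Delta=\mathcal H^1(K)-L(p)=\sum_e\Delta_e+\mathcal H^1\Big(K\setminus\bigcup_eg_e\Big).$$
By (5.2), $\Delta\to0$.

For small $\lambda$ and large $k$, the edges of $N$ have lengths in $[\lambda/2,5\lambda]$, and adjacent edges make obtuse angles. Two edges, or an edge and a vertex, that are disjoint in $\Gamma$ are at distance at least $\lambda/2$.

**Step 3: a retraction onto $N$.** For $z\in S$, let $u(z)=d(z,N)$, and let $m(z)$ be the distance to the vertex set. The set $W=\{u<\lambda/100\}$ contains $K$ for large $k$.

At points of $W$ where $m>0$ and $u\le m/5$, the nearest point $y(z)\in N$ is unique, and locally $y$ is the projection onto a fixed great circle. At points of $W$ where $u\ge m/10$, there is a unique nearest vertex $a$. If both conditions hold, $y(z)$ lies on an edge issuing from $a$. Define $\Pi:W\to N$ as follows:

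* $\Pi(z)=y(z)$ on the open set $W'=W\cap\{u<m/10\}$;
* $\Pi(z)=a$ where $u\ge m/5$;
* in between, $\Pi(z)$ is the point of the arc $[a,y(z)]$ at distance $(2-10u/m)\,d(a,y(z))$ from $a$.

In the transition region, $\operatorname{lip}(u/m)\le C/m$ and $d(a,y)\le2m$. So $\Pi$ is locally $C_0$-Lipschitz and $|\Pi(z)-z|\le C_0u(z)$, with an *absolute* constant $C_0\ge2$. On $W'$ we have $\operatorname{lip}\Pi\le1/\cos u\le1+u^2$.

Put $\Lambda=1+u^2$ on $W'$ and $\Lambda=C_0$ on $W\setminus W'$. The function
$$\Phi(z)=\big(1+\lambda^{-2}|\Pi(z)-z|^2\big)\Lambda(z)$$
is bounded and upper semicontinuous. We claim that
$$\int_K\Phi\,d\mathcal H^1\le L(p)+C_1\Delta,\qquad\text{with $C_1$ independent of $\lambda$.}\tag{5.4}$$

Let $e=[a,b]$ and $z\in g_e$. Label the ends so that $m_e:=d(z,a)\le d(z,b)$. Then
$$d(z,e)^2\le3m_e\big(d(z,a)+d(z,b)-|e|\big)\le3m_e\Delta_e.\tag{5.5}$$
Indeed, if the nearest point $y$ of $e$ is $a$, then $d(z,b)\ge|e|$ and the first inequality is immediate. Otherwise $d(z,b)\ge d(y,b)$. With $t=d(a,y)$, the identity $\cos m_e=\cos t\,\cos d(z,e)$ gives
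$$m_e(m_e-t)\ge\cos t-\cos m_e\ge d(z,e)^2/3.$$
This proves the first inequality. The second holds because $g_e$ passes through $z$.

Since $\mathcal H^1(g_e)\le6\lambda$ and $u<\lambda$ on $K$, inequality (5.5) yields
$$\int_Ku^2\,d\mathcal H^1\le C\lambda^2\Delta.$$

It also shows that $g_e$ lies within $o(1)$ of $e$, and hence stays at distance at least $\lambda/4$ from all other vertices. Thus a point $z\in g_e\setminus W'$ satisfies $d(z,e)\ge m_e/10$, and (5.5) gives $m_e\le300\Delta_e$. The subarc of $g_e$ from $a$ to $z$ then has length at most
$$\mathcal H^1(g_e)-d(z,b)\le\Delta_e+m_e\le301\Delta_e .$$
Counting both ends of each arc, we get $\mathcal H^1(K\setminus W')\le602\Delta$. Since $\Phi\le1+C\lambda^{-2}u^2+C\mathbf 1_{W\setminus W'}$, the claim (5.4) follows.

**Step 4: the competitor.** We require $\lambda\le1/(4C_1)$. For $1-\lambda\le s\le1$ set
$$\Xi(s,z)=s\Big(z+\frac{1-s}\lambda\big(\Pi(z)-z\big)\Big).$$
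Here $\operatorname{lip}_z\Xi\le s\Lambda$. Put $\xi=\Pi(z)-z$. Since $|z|=|\Pi(z)|=1$, we have $z\cdot\xi=-|\xi|^2/2$, and therefore $|\partial_s\Xi|^2\le1+2\lambda^{-2}|\xi|^2$. So the hypothesis of Lemma 1 holds with $a=1-\lambda$ and our function $\Phi$.

For $0\le s\le1-\lambda$ we move the vertices of the net. For $p'$ near $p_0$, let $\gamma_{p'}$ map $K^0$ onto the geodesic net with vertices $p'$, with constant speed on each edge. For a small $\kappa>0$ set
$$p(s)=\exp_p\big(-\kappa(1-2s)_+\nabla L(p)\big),\qquad\Xi(s,z)=s\,\gamma_{p(s)}\big(\gamma_p^{-1}(\Pi(z))\big).$$
The two definitions of $\Xi$ agree at $s=1-\lambda$. The set $\Xi([0,1-\lambda]\times W)$ is parametrized by $s\gamma_{p(s)}$ on $[0,1-\lambda]\times K^0$. Since $|\gamma_{p(s)}|=1$, and by Taylor's formula,
$$|\partial_s(s\gamma_{p(s)})|\le1+C_X\kappa^2|\nabla L(p)|^2,$$
$$L(p(s))\le L(p)-\big(\kappa(1-2s)_+-C_X\kappa^2\big)|\nabla L(p)|^2 .$$
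Multiply these bounds and integrate against $s\,ds$. For $\kappa=\kappa(X)$ small, the area of this set is at most $\frac12(1-\lambda)^2L(p)-c_X|\nabla L(p)|^2$.

Lemma 1 and (5.4) now give
$$\theta(1)\le\tfrac12L(p)+\lambda C_1\Delta-c_X|\nabla L(p)|^2+\omega(1).$$
Since $\ell(1)=L(p)+\Delta$, it follows that
$$\mathcal D(1)\ge\tfrac14\Delta+c_X|\nabla L(p)|^2.\tag{5.6}$$
Finally,
$$2|\theta(1)-\theta(X)|\le|L(p)-L(p_0)|+\Delta+2\mathcal D(1)+2\omega(1).$$
Raise this to the power $q$ given by (F6), and use (5.6). This proves (5.1). ∎

## 6. Uniqueness of tangent cones

For the $C^1$ theorem we need uniqueness in a form that is uniform in the base point.

**Proposition 7.** *Let $E_k\to F$ be Dini admissible, and let $y_k\in E_k$ converge to $y$. Suppose that $F$ agrees near $y$ with $y+X$, where $X$ is a minimal cone, and that $\theta_{E_k}(y_k)=\theta(X)$. Then $(E_k)_{y_k,s_k}\to X$ for every sequence $s_k\to0$.*

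*Proof.* Translate so that $y_k=0$. There is $r_0>0$ such that, for large $k$ and all good $r\le r_0$,
$$|\theta_k(r)-\theta(X)|^q\le C\big(\mathcal D_k(r)+\omega_k(r)\big).\tag{6.1}$$
Otherwise, rescaling by violating radii that tend to $0$ would contradict Lemma 4(b) and Proposition 6. After a fixed dilation, $r_0=1$ and $F=X$ in $B_2$. Fix a large $k$ and drop the index.

**Step 1: summability.** For $t\ge0$ put
$$\Omega(t)=4\int_t^\infty\omega(e^{-v})\,dv,\qquad G(t)=\theta(e^{-t})-\theta(X)+\Omega(t).$$
By (2.2) and (6.1), for $t<t'$,
$$G(t)-G(t')\ge c\int_t^{t'}|G-\Omega|^q+\frac12\int_{E\cap\{e^{-t'}\le|y|<e^{-t}\}}\frac{|y^\perp|^2}{|y|^4}.\tag{6.2}$$
Thus $G$ is nonincreasing, and it tends to $0$ at infinity.

If $G(2t)>2\Omega(t)$, then $G>2\Omega$ on $[t,2t]$. The nondecreasing function $G^{1-q}$ then has derivative at least $c$ almost everywhere on that interval. So in all cases
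$$G(2t)\le2\Omega(t)+\min\big(G(0),\,Ct^{-1/(q-1)}\big).\tag{6.3}$$

By (F1), the integral of $|y|^{-2}$ over the annular part of $E$ in (6.2) is at most $C(1+t'-t)$. Apply Cauchy–Schwarz on the intervals $[0,2]$ and $[2^j,2^{j+1}]$, $j\ge1$. This gives
$$I:=\int_{E\cap B_1}\frac{|y^\perp|}{|y|^3}\le CG(0)^{1/2}+C\sum_{j\ge1}\big(2^jG(2^j)\big)^{1/2}.$$
Because $q<2$, the last term of (6.3) contributes at most $CG(0)^{1-q/2}$ to the sum.

For the other term, put $b_i=\omega(e^{-2^i})^{1/2}$. Since $\omega$ is monotone, $\Omega(2^j)\le4\sum_{i\ge j}2^ib_i^2$. Hence
$$\sum_{j\ge0}\big(2^j\Omega(2^j)\big)^{1/2}\le2\sum_{i\ge j\ge0}2^{(i+j)/2}b_i\le C\sum_{i\ge0}2^ib_i\le C\int_0^1\sqrt\omega\,\frac{dr}r .$$
Therefore
$$I\le C\mathcal E,\qquad\text{where }\ \mathcal E=G(0)^{1-q/2}+\int_0^1\sqrt\omega\,\frac{dr}r.$$

**Step 2: variation of the rescaled measures.** Let $V$ be a $C^1$ vector field compactly supported in $B_r$, with $r\le1$. Apply (2.1) to $\mathrm{id}+tV$ with $t=\pm\sqrt{\omega(r)}/\|DV\|_\infty$, or let $t\to0$ if $\omega(r)=0$. Expanding the Jacobian and using (F1), we obtain
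$$\Big|\int_E\operatorname{div}_EV\Big|\le C\sqrt{\omega(r)}\,r^2\|DV\|_\infty .$$

For $\phi\in C_c^\infty(B_1)$, put $M(r)=\int_{E_{0,r}}\phi\,d\mathcal H^2$ and $V(y)=\phi(y/r)\,y$. Then
$$rM'(r)=-r^{-2}\int_E\operatorname{div}_EV-r^{-3}\int_E\nabla\phi(y/r)\cdot y^\perp,$$
so
$$|M'(r)|\le C\|\phi\|_{C^1}\Big(\frac{\sqrt{\omega(r)}}r+r^{-4}\int_{E\cap B_r}|y^\perp|\Big).\tag{6.4}$$
By Fubini's theorem and Step 1,
$$|M(1)-M(s)|\le C\|\phi\|_{C^1}\,\mathcal E\qquad(0<s<1).\tag{6.5}$$

As $k\to\infty$, we have $\mathcal E\to0$. Thus every limit of $(E_k)_{0,s_k}$ carries the same measure as $X$ in $B_1$. It is a cone by Lemma 4(b), so it equals $X$. ∎

*Proof of Theorem B(1).* Suppose that $E_{x,r_k}\to X$ and $E_{x,r'_k}\to X'$, where $r_k,r'_k\to0$. Pass to a subsequence of $(r'_k)$ so that $r'_k/r_k\to0$. Proposition 7 gives $X'=X$. ∎

*Proof of Theorem B(3).* After a fixed rescaling, (6.3) gives $G(t)=O(t^{-1/(q-1)})$. Apply (6.5) to $E_{x,r}$ and let $s\to0$. With $b=(2-q)/(2q-2)$, we get
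$$\Big|\int_{E_{x,r}}\phi-\int_X\phi\Big|\le C_E\|\phi\|_{C^1}|\log r|^{-b}.$$
Suppose one of the two sets has a point in $B_{1/2}$ at distance at least $d$ from the other, where $0<d<1/2$. A bump function of radius $d$ and (F1) give $d^3\le C_E|\log r|^{-b}$. Take $\beta=b/3$. ∎

*Proof of Theorem B(4).* Assume $0\in E$. By (F1)–(F3), $\theta(r)$ increases to a finite limit $\theta_\infty$, and every limit of $E_{0,r}$ as $r\to\infty$ is a minimal cone of that density. By Proposition 6, (6.1) holds for all large good $r$, with $\theta_\infty$ in place of $\theta(X)$.

So $G(t)=\theta_\infty-\theta(e^t)$ satisfies (6.2) for large $t$, with $\Omega=0$ and the annuli $\{e^t\le|y|<e^{t'}\}$. The argument of Step 1 gives $\int_{E\setminus B_1}|y^\perp||y|^{-3}<\infty$. By (6.4), each $M(r)$ converges as $r\to\infty$. ∎

## 7. The $C^1$ parametrization

**Lemma 8.** *Let $E_k\to F$ be Dini admissible, and let $z\in F$ be tame with model $Z$. For some $r>0$ and all large $k$, there are $C^1$ maps $\Psi_k:B(z,r)\to\mathbb R^n$, converging to the identity in $C^1$, such that $E_k\cap B(z,r)=\Psi_k^{-1}(z+Z)$.*

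*Proof.* Take $z=0$. We work in a neighborhood of $0$ that does not depend on $k$ and may shrink finitely many times. All $o(1)$ terms are uniform there as $k\to\infty$.

**The planar case.** By Lemma 4(a), all points of $E_k$ near $0$ are $P$-points. Let $y_k\ne y'_k$ be such points, and put $s_k=|y'_k-y_k|$. The unit secants $(y_k'-y_k)/s_k$ accumulate only in $Z$. This follows from Proposition 7 if $s_k\to0$, and from $E_k\to F$ if $s_k$ stays away from $0$.

So $E_k$ lies in the graph over $Z$ of a function $u_k$ with Lipschitz constant $o(1)$. By Lemma 5(b) and Brouwer degree, its projection covers a fixed disk.

Now fix $k$ and $y\in E_k$, and apply the statement about secants to the blow-ups of $E_k$ at $y$. It shows that secants whose two endpoints tend to $y$ accumulate only in the plane $T_yE_k$. Thus $u_k$ is strictly differentiable at every point, and so it is $C^1$. Take $\Psi_k(\xi,w)=(\xi,w-u_k(\xi))$ on $Z\times Z^\perp$.

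**The $Y$ case: the spine.** Let $A$ be the spine of $Z$, and use coordinates $(t,w)\in\mathbb R\times A^\perp$. The faces are $H_j=\{(t,se_j):s\ge0\}$, where the $e_j$ are unit vectors with $e_1+e_2+e_3=0$.

Let $\Sigma_k$ be the set of $Y$-points of $E_k$ near $0$. It is relatively closed and accumulates only on $A$, and all other nearby points of $E_k$ are $P$-points. Proposition 7 gives
$$(E_k)_{w_k,s_k}\to Z\qquad\text{whenever }w_k\in\Sigma_k\text{ and }s_k\to0.\tag{7.1}$$
In particular, $T_{w_k}E_k\to Z$.

By (7.1) and Lemma 4(a), the unit secants of $\Sigma_k$ accumulate only in $A$. So $\Sigma_k$ lies in a graph $w=\zeta_k(t)$ with Lipschitz constant $o(1)$. By Lemma 5(c), its projection to $A$ is $o(1)$-dense.

This projection has no gap. Otherwise, rescale at the point of $\Sigma_k$ above an end of the gap, at a scale much smaller than the gap. Then (7.1) and Lemma 5(c) produce a $Y$-point above the gap.

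The blow-up argument of the planar case shows that $\zeta_k$ is $C^1$. Put $J_k(t,w)=(t,w-\zeta_k(t))$ and $E'_k=J_k(E_k)$. Then $J_k\to\mathrm{id}$ in $C^1$.

**The $Y$ case: the sheets.** By (7.1) and $E_k\to F$,
$$\operatorname{dist}(y,Z)\le o(1)\operatorname{dist}(y,A)\qquad\text{for }y\in E_k'.$$
So $E'_k\setminus A$ splits into three parts, lying in thin wedges around the $H_j$.

Given any points $(t_k,s_ke_j)$ with $s_k>0$, put $w_k=(t_k,\zeta_k(t_k))$. Apply the planar case to a convergent subsequence of $(E_k)_{w_k,s_k}$, at the point $(0,e_j)$. Since the points were arbitrary, the $j$-th part is a $C^1$ graph
$$\{(t,\,se_j+u_j(t,s)):s>0\},\qquad u_j\perp H_j,\qquad |u_j|/s+|Du_j|=o(1).$$
In particular, the tangent planes of $E_k$ at $P$-points are $o(1)$-close to the planes of the faces of $Z$.

Fix $k$ and $y\in\Sigma_k$, and apply this last statement to the blow-ups of $E_k$ at $y$. The tangent planes at $P$-points tending to $y$ accumulate only on the three planes of $T_yE_k$. Exactly one of these is close to the plane of $H_j$. Hence $Du_j$ extends continuously to $s=0$. So $u_j$ is $C^1$ up to the boundary, with $u_j(t,0)=0$.

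**The $Y$ case: extension to the ambient space.** The span of $DJ_k(y)\,T_yE_k$ is three-dimensional and contains $A$. So the three vectors $v_j(t)=e_j+\partial_su_j(t,0)$ in $A^\perp$ span only a plane. As $v_j=e_j+o(1)$, there are continuous functions $\mu_j=1+o(1)$ with
$$\sum_j\mu_j(t)v_j(t)=0,\qquad\sum_j\mu_j(t)=3.$$
The function $\sigma_j(t,s)=\int_t^{t+s}\mu_j$ is $C^1$, and $\sigma_j-s$ is $o(1)$ in $C^1$. Put
$$g_j(t,s)=(\sigma_j-s)e_j+u_j(t,\sigma_j).$$
Then $(t,se_j+g_j(t,s))$ parametrizes the $j$-th sheet, and
$$\|g_j\|_{C^1}=o(1),\qquad g_j(t,0)=0,\qquad\sum_j\partial_sg_j(t,0)=0.$$

Extend $g_j$ oddly in $s$, and define the $C^1$ map $g^0(t,w)=\frac23\sum_jg_j(t,w\cdot e_j)$. Since $e_i\cdot e_j=-\frac12$ for $i\neq j$, the remainder $\tilde g_j(t,s)=g_j(t,s)-g^0(t,se_j)$ vanishes on $s=0$ together with its gradient.

Choose smooth functions $\chi_j$ on the unit sphere of $A^\perp$ with $\chi_j(e_i)=\delta_{ij}$. Then
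$$g(t,w)=g^0(t,w)+\sum_j\chi_j(w/|w|)\,\tilde g_j(t,|w|)$$
is $C^1$, has $C^1$-norm $o(1)$, and satisfies $g(t,se_j)=g_j(t,s)$ for $s\ge0$. Take $\Psi_k=(\mathrm{id}+g)^{-1}\circ J_k$. ∎

*Proof of Theorem B(2).* Let $x=0$. The sequence $E_k=2^kE$ is Dini admissible and converges to $X$.

Cover $\{\frac12\le|y|\le2\}$ by finitely many small balls $B^i$. Each is either given by Lemma 8, with maps $\Psi_{k,i}$, or has closure disjoint from $X$, in which case we put $\Psi_{k,i}=\mathrm{id}$. For large $k$, we have $E_k\cap B^i=\Psi_{k,i}^{-1}(X)$.

Choose nonnegative $\psi_i\in C_c^\infty(B^i)$ with $\sum_{k\in\mathbb Z}\sum_i\psi_i(2^ky)=1$ for $y\ne0$. For small $y$ set
$$\Psi(y)=\sum_{k,i}\psi_i(2^ky)\,2^{-k}\Psi_{k,i}(2^ky),\qquad\Psi(0)=0.$$
Only boundedly many terms are nonzero at each point, and $\Psi_{k,i}\to\mathrm{id}$ in $C^1$. Hence $\Psi(y)=y+o(|y|)$ and $D\Psi(y)\to I$ as $y\to0$. So $\Psi$ is a $C^1$ diffeomorphism from a neighborhood $V$ of $0$ onto a small ball $B_\rho$.

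Let $y\in E\setminus\{0\}$ be small. In a ball $B(y,c_X|y|)$, the cone $X$ agrees with a translate of a plane or a $Y$-cone. The points averaged in $\Psi(y)$ lie in $X$, within $o(|y|)$ of $y$. The tangent cones of $X$ at these points are the images of $T_yE$ under linear maps $I+o(1)$.

If $y$ is a $Y$-point, these points therefore all lie on the spine. If $y$ is a $P$-point, they all lie on the same open face, because the planes of different faces meet at $60^\circ$. Spines and open faces are convex. So $\Psi(E\cap V)\subset X$, and $\Psi$ maps $P$-points into the regular part $X_{\rm reg}$ of $X\setminus\{0\}$, and $Y$-points outside it.

Consequently $\Psi(E\cap V)\cap X_{\rm reg}$ is open in $X_{\rm reg}\cap B_\rho$, being the image of a surface under an immersion. It is also relatively closed. It meets every component of $X_{\rm reg}\cap B_\rho$, because the tangent cone of $\Psi(E\cap V)$ at $0$ is $X$. So it equals $X_{\rm reg}\cap B_\rho$. Taking closures gives $\Psi(E\cap V)=X\cap B_\rho$. ∎

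## 8. Proof of Theorem C

We use the familiar example of a slowly rotating plane. Put $b=\min(1,\sqrt h)$, so that $b$ is nondecreasing and $b(r)/r$ is nonincreasing. Fix a small $\varepsilon>0$. Averaging $\varepsilon b(rs)$ against a smooth probability density in $s\in(\frac12,1)$ gives a smooth function $a$ with
$$\tfrac12\varepsilon b\le a\le\varepsilon b,\qquad r|a'|\le C\varepsilon b.$$
Let $\alpha(r)=\int_r^1a(s)\,ds/s$, and define
$$E=\{0\}\cup\big\{r\,(\cos\phi,\ \sin\phi\cos\alpha(r),\ \sin\phi\sin\alpha(r)):r>0,\ \phi\in\mathbb R\big\}\subset\mathbb R^3\subset\mathbb R^n .$$
As $r\to0$, we have $\alpha(r)\to\infty$ and $r\alpha'(r)\to0$. So every plane of $\mathbb R^3$ containing the first axis is a blow-up limit of $E$ at $0$.

Consider a deformation $\varphi_t$ whose moved points and their images lie in a set $Q$ of diameter $<\delta$. We may assume that $Q$ contains a point $y_0\in E$. We find a topological disk $D\subset E$ that contains $E\cap Q$ in its interior and has two properties:

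* an orthogonal projection maps $\partial D$ homeomorphically onto the boundary of a round disk $D'$;
* $\mathcal H^2(D)\le\mathcal H^2(D')+C\varepsilon^2h(\delta)\delta^2$.

If $|y_0|\le100\delta$, take $D=E\cap\overline B_{102\delta}$. Its boundary is a great circle. Its area element is $r(1+a^2\sin^2\phi)^{1/2}\,dr\,d\phi$, and $a\le102\,\varepsilon b(\delta)$ on $D$.

Suppose instead that $|y_0|>100\delta$. On the annulus $|y_0|/2\le|y|\le2|y_0|$, the parametrization of $E$ differs from a linear isometry by $O(\varepsilon b(|y_0|))$ in the scale-invariant $C^2$ norm. So near $y_0$, the set $E$ is a graph over its tangent plane, with second derivatives at most
$$C\varepsilon b(|y_0|)/|y_0|\le C\varepsilon b(\delta)/\delta.$$
Take for $D$ the part of this graph above the disk of radius $2\delta$ about $y_0$. Its slope is at most $C\varepsilon b(\delta)$.

In both cases $\varphi_1$ fixes $\partial D$. By degree, the projection of $\varphi_1(D)$ contains $D'$. Hence
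$$\mathcal H^2(E\setminus\varphi_1(E))-\mathcal H^2(\varphi_1(E)\setminus E)=\mathcal H^2(D)-\mathcal H^2(\varphi_1(D))\le C\varepsilon^2h(\delta)\delta^2 .$$
For small $\varepsilon$, the set $E$ is almost minimal with gauge $h$. ∎
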